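# The Competitive Ratio of Online Matching for Every Placement of Servers on the Line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, the optimal competitive ratio of online matching for each individual placement of servers on the real line. The ratio is $\Theta(\sqrt\Lambda)$, where $\Lambda-1$ is the largest entropy of the gap lengths in an interval between two server locations. It is the same for deterministic and randomized algorithms, and it does not depend on the number of servers at each location. One deterministic algorithm attains it for all placements. In particular, online transportation on the line with $k$ locations and arbitrary capacities has worst-case competitive ratio $\Theta(\sqrt{\log k})$. We also obtain a characterization of the families of placements that admit a constant ratio.

## 1 Introduction

In online matching on the line, we are given a multiset $S$ of $n$ servers in $\mathbb R$. The distinct server locations $v_1<\dots<v_k$ are called *sites*. At most $n$ requests $r_1,r_2,\ldots\in\mathbb R$ arrive one at a time. Each must be assigned at once, and irrevocably, to a free server, at a cost equal to their distance. When the number of servers at a site is viewed as its capacity, the problem is called *online transportation*.

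Let OPT be the cost of the best offline assignment. An algorithm is *$c$-competitive on $S$* if its expected cost is at most $c\cdot\mathrm{OPT}$ on every request sequence. We want to know the smallest possible $c$ for each $S$.

The answer involves the *gaps* $\ell_h=v_{h+1}-v_h$. Define

$$\Lambda(S)=1+\max_{i<j}\ \sum_{h=i}^{j-1}\frac{\ell_h}{v_j-v_i}\,\log_2\frac{v_j-v_i}{\ell_h},$$

with $\Lambda(S)=1$ if $k=1$. Each sum is the entropy of a probability distribution, so $\Lambda(S)\le 1+\log_2k$. Sums of this kind are classical in harmonic analysis [3].

Online metric matching is due to Kalyanasundaram and Pruhs [6] and to Khuller, Mitchell and Vazirani [7]. On the line, Gupta and Lewi [4] gave a randomized $O(\log n)$-competitive algorithm. The deterministic ratio was reduced to $o(n)$ in [1], to $O(\log^2n)$ in [9], and to $O(\log n)$ by Raghvendra [11]. Local symmetric algorithms cannot do better [2]. Peserico and Scquizzato [10] proved a lower bound of $\Omega(\sqrt{\log n})$ for equally spaced servers, and a recent preprint [13] gives a matching randomized algorithm. (The $\Omega(\log n)$ lower bound claimed in the preprint [14] is incompatible with [13] and with our results.) In terms of the number of sites, the best deterministic bound we have found in the literature is $O(\log^2k)$ [12].

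Nayyar and Raghvendra [9] studied guarantees that depend on the placement. They used a parameter $\mu(S)$, the largest ratio of tour length to diameter over subsets of $S$. They showed that the deterministic ratio lies between $\Omega(\mu)$ and $O(\mu\log^2n)$, and asked whether one algorithm can be $O(\mu)$-competitive on all placements. On the line $\mu=2$, so [10] answers this negatively. This leaves open which parameter governs the ratio, and whether one algorithm is optimal for all placements.

**Our Contribution:** We answer both questions for the line.

**Theorem 1.** *There is a deterministic algorithm that is $O(\sqrt{\Lambda(S)})$-competitive on every $S$. For every $S$, every randomized algorithm has competitive ratio $\Omega(\sqrt{\Lambda(S)})$ on $S$. Both constants are absolute.*

Thus the algorithm is $O(\sqrt{\log k})$-competitive for any capacities, which is tight for equally spaced sites. On no placement does randomization help by more than a constant factor. A family of placements admits a constant ratio exactly when $\Lambda$ is bounded on it. Geometric progressions and the finite stages of the Cantor set are examples.

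The algorithm (Section 2) maintains a fractional assignment by ascending prices and rounds it deterministically. The fractional rule is a version of the harmonic rule of [4] with edge weights that adapt to the input. The rounding groups distance scales into bands; Harada [5] uses a related grouping into blocks of $\sqrt{\log n}$ scales to bound recourse. The analysis needs a jump inequality analogous to Lépingle's inequality for martingales [8], which we prove directly. The lower bound (Section 3) extends the independent-rounds argument of [10] to arbitrary placements. We do not optimize the running time.

## 2 An $O(\sqrt\Lambda)$-competitive algorithm

We start with three standard simplifications.

1. *Requests are at sites.* Moving every request to its nearest site displaces the requests by at most OPT in total. This at most doubles the optimum and adds at most OPT to our cost.
2. *There are exactly $n$ requests.* For the analysis, append a request at every server that the optimum leaves free.
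3. *Gaps are integers.* Scale so that all gaps are at least 1 and round them up. Distances at most double, and $\Lambda$ at most triples.

Let $K_0$ be the least power of two with $K_0\ge\sqrt\Lambda$. We work on a path with vertices $0,\dots,L$ and unit edges $1,\dots,L$, where edge $e$ joins $e-1$ and $e$. Here $L=2^T$, $T$ is a multiple of $K_0$, and all sites lie in $\{1,\dots,L-1\}$.

An *interval* is a set of consecutive edges. Its *interior vertices* are those shared by two of its edges. A *node of level $l$* is an interval $\{j2^l+1,\dots,(j+1)2^l\}$. A node is *occupied* if one of its vertices is a site. The parameter $\Lambda$ enters the upper bound through the following lemma.

**Lemma 2.** *Let $U$ be a set of edges and $K\ge1$ an integer. The occupied nodes that are contained in $U$ and whose level is divisible by $K$ have total length $O((1+\Lambda/K)|U|)$.*

*Proof.* First let $K=1$. By passing to the maximal nodes in $U$, we may assume that $U$ is a node. The sites cut $U$ into pieces. In a piece of length $\ell$, the occupied nodes of level $l$ cover at most $\min(\ell,2^{l+1})$ edges. Summing over $l\le\log_2|U|$ gives $O(\ell+\ell\log_2(|U|/\ell))$.

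The two end pieces therefore contribute $O(|U|)$. The other pieces are consecutive gaps, of some total length $H$. For them,
$$\sum\ell\log_2(|U|/\ell)\le\Lambda H+H\log_2(|U|/H)=O(\Lambda|U|).$$

For general $K$, observe that the occupied nodes in $U$ containing a given edge have consecutive levels. If there are $c$ of them, at most $1+c/K$ have level divisible by $K$. ∎

### 2.1 The Algorithm

Algorithm 1 gives the outline, and the paragraphs below define its parts. A subscript $t$ refers to the state after request $r_t$. We write $\Delta a_t=a_t-a_{t-1}$, and $[x]_a^b$ for $x$ truncated to $[a,b]$.

> **Algorithm 1**
>
> 1. Let $y_0(v)$ be the number of servers at $v$. Set $s_0(e)=0$ and $\omega_0(e)=1/L$ for every edge $e$.
> 2. For $t=1,2,\dots$:
>    - (a) Remove one unit of mass from $y$ by the balancing rule.
>    - (b) Update the slopes $s$ and the weights $\omega$.
>    - (c) Update the modes of the cells and compute the target $G_t$.
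>    - (d) If a free server is located at $r_t$, use it. Otherwise use a free server $v$ minimizing $|r_t-v|+\|X_t-G_t\|_1$, where $X_t(e)$ counts the servers left of $e$ that are free after this choice.

**Masses and Flows:** The vector $y_t\ge0$ describes the free servers of a fractional solution. Step (a) removes a vector $x_t=y_{t-1}-y_t\ge0$ of total mass 1. Put
$$Y_t(e)=\sum_{v<e}y_t(v),\qquad f_0=0,\qquad \Delta f_t(e)=\sum_{v<e}x_t(v)-\mathbf 1[r_t<e].$$
So $f_t(e)$ is the net mass moved rightwards across $e$, and $f_t\equiv-Y_t\pmod 1$.

The fractional cost of step $t$ is $m_t=\|\Delta f_t\|_1=\sum_vx_t(v)|v-r_t|$. Let $M=\sum_tm_t$. The final flow $f^*=f_n$ is the number of servers minus the number of requests left of each edge. Hence $\mathrm{OPT}=\|f^*\|_1$.

**Slopes and Weights:** Given $\Delta f_t$, on each edge set
$$s_t=\big[s_{t-1}+\Delta f_t/\omega_{t-1}\big]_{-1}^{1},\qquad o_t=\Delta f_t-\omega_{t-1}\Delta s_t. \tag{1}$$
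Then increase the weight by $|o_t|$. We call $o_t$ the *overflow*. If $o_t\ne0$, then $s_t=\operatorname{sign}o_t$.

Let $C=2^{17}$. The weights are *regular* if, in every interval $I$, fewer than $|I|/8$ edges have weight above $C\min_I\omega$. While some $I$ violates this condition, double the weight of a lightest edge of $I$. Doubling never changes the maximum weight, so the process terminates. The result is $\omega_t$. Note that $|o_t|\le\Delta\omega_t$.

**The Balancing Rule:** Take as much mass as possible, up to one unit, from $r_t$ itself. Divide the remaining demand between the two sides of $r_t$, and on each side take the nearest available mass.

A division determines $\Delta s_t$ through (1). Let $P_{\rm left}$ and $P_{\rm right}$ be the sums of $|\Delta s_t|$ over the two sides. Each is continuous and nondecreasing in the mass taken from its side, and is zero if that mass is zero. So there is a division for which either $P_{\rm left}=P_{\rm right}$, or the side with the smaller value has no mass left. Choose such a division.

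Define the *price increment* $\varphi_t$ on vertices by
$$\varphi_t(r_t)=\max(P_{\rm left},P_{\rm right}),\qquad \varphi_t(e)-\varphi_t(e-1)=\Delta s_t(e).$$
It is nonnegative, nonincreasing away from $r_t$, and zero wherever $y_t>0$.

**Two Roundings:** Let $\varepsilon=1/32$, $\alpha_1=12\varepsilon$ and $\alpha_2=18\varepsilon$. For $u\in\{1,2\}$, call $[\alpha_u,\alpha_u+\varepsilon]$ *ramp $u$*, and define
$$\rho_u(j+x)=j+\big[(x-\alpha_u)/\varepsilon\big]_0^1\qquad(j\in\mathbb Z,\ 0\le x<1).$$
Both functions are monotone and $(1/\varepsilon)$-Lipschitz. They agree unless the fractional part of the argument lies in $[12\varepsilon,19\varepsilon]$.

An edge is *active* from the first time at which $Y_t(e)\bmod1\in[11\varepsilon,20\varepsilon]$.

**Drained Nodes:** The *mass* of an interval is the total of $y_t$ over its interior vertices. This equals the variation of $Y_t$ on the interval. A node is *drained* if its mass is at most $\varepsilon$. Drained nodes stay drained, and single edges are always drained.

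Let $\operatorname{lev}_t(e)$ be the level of the largest drained node containing $e$. It is nondecreasing in $t$, and less than $T$ for $t<n$.

**Cells and Modes:** A *cell* is a triple $Q=(I,b,K)$, where $K\le K_0$ is a power of two, $b$ is a nonnegative multiple of $K$, and $I$ is a node of level $b+K$. It *contains* the pairs $(e,l)$ with $e\in I$ and $b\le l<b+K$.

Cells with $K=K_0$ are *base cells*. For $K\ge2$, the children of $Q$ are $(I,b+K/2,K/2)$ and all cells $(I',b,K/2)$ with $I'\subseteq I$. They partition the pairs of $Q$.

Each cell has the following nondecreasing counters.

- $A_t(Q)$ is the total length of the level-$b$ nodes in $I$ all of whose edges are active. If $I$ is not occupied, we set $A_t(Q)=0$.
- $A^u_t(Q)$, for $u=1,2$, is the total length of the level-$b$ nodes $D\subseteq I$ with the following property: at some time $t'\le t$, $D$ was drained, $I$ was not, and $Y_{t'}(e)\bmod1$ lay in ramp $u$ for some $e\in D$.
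- The *budget* $\beta_t(Q)$ is $A_t(Q)$ rounded up to a power of two, or 0 if $A_t(Q)=0$.

The *mode* of $Q$ is 1 if $KA_t^1\le\beta_t$. Otherwise it is 2 if $KA^2_t\le\beta_t$. Otherwise it is *split*. Since $A^u_t\le A_t$, a cell with $K=1$ is never split. A cell is *visible* if all its proper ancestors are split.

**The Target:** For $t<n$, exactly one visible cell that is not split contains $(e,\operatorname{lev}_t(e))$. We say that it *governs* $e$. If its mode is $u_t(e)$, then
$$G_t(e)=\rho_{u_t(e)}(Y_t(e)).$$
We set $G_n=0$. Note that $G_0=X_0$.

### 2.2 Analysis of the Algorithm

A single rounding threshold would not suffice, because an adversary could keep $Y_t\bmod1$ near it at every scale. To defeat both thresholds in a cell, the adversary must make $Y_t\bmod1$ change by a constant before the cell drains. We will show that such changes are rare.

All bounds are expressed through the total final weight $V=\sum_e\omega_n(e)$.

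#### 2.2.1 An Upper Bound on the Total Weight

**Lemma 3.** *$V=O(\mathrm{OPT}+1)$. Moreover, $|f_t(e)|\le2\omega_n(e)$ for all $t$ and $e$.*

*Proof.* We use a standard covering fact. Suppose each interval of a family has at least an $\alpha$ fraction of its edges in $U$. Then the union of the family has size at most $2|U|/\alpha$, because a minimal subcover covers each edge at most twice.

Let $\omega^*(e)$ be the largest $\lambda$ such that some interval $I\ni e$ has at least $|I|/8$ edges with $\omega_n\ge\lambda$. The covering fact gives $\sum_e\omega^*(e)\le16V$. Immediately after a doubling, the weight of $e$ is at most $2\omega^*(e)/C$.

Consider the offset $p=f-\omega s$. Update (1), together with the increase by $|o_t|$, leaves $p$ unchanged. A doubling changes $p$ by at most the increase in weight. Hence
$$|p|\le\min(\omega_n,\ 2\omega^*/C).$$
This proves the second claim.

Put $g=|f^*|+2\omega^*/C$ and $\Gamma=\max_t|f_t-f^*|$. Immediately after an overflow, the weight equals $|f-p|$. Looking at the last change of each weight, we obtain
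$$\omega_n\le1/L+g+\Gamma. \tag{2}$$

The price $\pi_t=\sum_{t'\le t}\varphi_{t'}$ is nonnegative, vanishes where $y_t>0$, and satisfies $\pi_t(e)-\pi_t(e-1)=s_t(e)$. Extend $f_t-f^*$ by zero beyond both ends of the path. When we cross a vertex $v$ from left to right, $f_t-f^*$ changes by the number of future requests at $v$ minus $y_t(v)$.

Fix $\lambda>0$, and let $J$ be a maximal interval on which $f_t-f^*>2\lambda$. Its right endpoint has positive mass and thus price zero. Therefore $\sum_{e\in J}s_t(e)\le0$.

On $J$, the condition $g\le\lambda$ implies $\omega_ts_t=f_t-p>\lambda$. If also $\omega_n\le64\lambda$, then $s_t>1/64$. It follows that either

- at least a $1/128$ fraction of $J$ has $g>\lambda$, or
- at least a $1/4$ fraction of $J$ has $\omega_n>64\lambda$.

Otherwise more than half of the slopes would exceed $1/64$ and less than a $1/128$ fraction would be negative, making the sum positive.

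A maximal interval with $f_t-f^*<-2\lambda$ is handled symmetrically, using its left endpoint. Thus
$$|\{\Gamma>2\lambda\}|\le256\,|\{g>\lambda\}|+8\,|\{\omega_n>64\lambda\}|.$$
Integrating over $\lambda$ gives $\sum\Gamma\le512\sum g+V/4$. With (2),
$$V\le1+513\,(\mathrm{OPT}+32V/C)+V/4\le1+513\,\mathrm{OPT}+V/2.\qquad∎$$

#### 2.2.2 The Cost of the Fractional Solution

For a set $\mathcal T$ of times, define its *energy* by
$$E(\mathcal T)=\frac12\sum_{t\in\mathcal T}\langle\Delta s_t,\Delta f_t\rangle+\sum_{\substack{t,t'\in\mathcal T\\ t<t'}}\langle\Delta s_t,\Delta f_{t'}\rangle .$$

**Lemma 4.** *All terms of $E(\mathcal T)$ are nonnegative, and $\langle\Delta s_t,\Delta f_{t'}\rangle=\varphi_t(r_{t'})$ for $t<t'$. Moreover, $E(\{1,\dots,n\})\le V$.*

*Proof.* By (1), $\Delta s_t\Delta f_t\ge0$ on each edge. Summation by parts gives
$$\langle\Delta s_t,\Delta f_{t'}\rangle=\varphi_t(r_{t'})-\sum_vx_{t'}(v)\varphi_t(v).$$
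For $t<t'$ the last sum vanishes, since $x_{t'}\le y_t$.

Let $\bar s_t=(s_{t-1}+s_t)/2$. The total energy is $\sum_t\langle\bar s_t,\Delta f_t\rangle$. On each edge put $W=\omega(1+s^2)/2$. Since $s_t^2=1$ whenever $o_t\ne0$,
$$\bar s_t\Delta f_t=\tfrac12\omega_{t-1}(s_t^2-s_{t-1}^2)+\bar s_to_t\le\Delta W_t.$$
Sum this over times and edges, and use $0\le W\le\omega_n$. ∎

**Lemma 5.** *$M=O(\sqrt\Lambda\,V)$.*

*Proof.* Fix $t$. Number the edges on each side of $r_t$ outwards by $d(e)=1,2,\dots$. Let $\kappa(d)$ be the minimum of $\omega_{t-1}$ over all edges with $d(e)\le d$, on both sides. Put $z(e)=|\Delta f_t(e)|\le1$. The function $\kappa$ is nonincreasing, and $z$ is nonincreasing outwards on each side.

Consider one side and a power of two $h$ not exceeding its length. Let $z_h$ be the value of $z$ on its $h$-th edge. By regularity, at least $h/4$ of its edges with $h/2<d(e)\le h$ have weight at most $C\kappa(h)$. Each of these satisfies
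$$z_h\le z(e)\le C\kappa(d(e))|\Delta s_t(e)|+\Delta\omega_t(e).$$
The side contributes at most $\sum_hhz_h$ to $m_t$. Hence
$$m_t\le4C\sum_e\kappa(d(e))|\Delta s_t(e)|+4\sum_e\Delta\omega_t(e). \tag{3}$$

Say that an edge *crosses* height $a$ if $\varphi_t>a$ at exactly one of its endpoints. Edge $e$ crosses a set of heights of measure $|\Delta s_t(e)|$, and each height is crossed at most once on each side. Assign every crossed height to its crossing edge with the smaller $d(e)$, breaking ties arbitrarily. Let $\nu(e)\le|\Delta s_t(e)|$ be the measure assigned to $e$. Since $\kappa$ is nonincreasing,
$$\sum_e\kappa(d(e))|\Delta s_t(e)|\le2\sum_e\kappa(d(e))\nu(e). \tag{4}$$

Let $q(e)$ be the number of later requests at distance less than $d(e)$ from $r_t$. If height $a$ is assigned to $e$, then $\varphi_t>a$ at all these requests. Therefore
$$\sum_e\nu(e)\big(q(e)+z(e)\big)\le\sum_{t'>t}\varphi_t(r_{t'})+\langle\Delta s_t,\Delta f_t\rangle. \tag{5}$$

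Call the pair $(t,e)$ *rich* if $q(e)+z(e)\ge\kappa(d(e))/\sqrt\Lambda$, and *poor* otherwise. By (5) and Lemma 4, the sum of $\kappa(d(e))\nu(e)$ over all rich pairs is at most $2\sqrt\Lambda\,V$.

For a poor pair we use $\kappa(d(e))\nu(e)\le\omega_{t-1}(e)|\Delta s_t(e)|\le z(e)$. Choose $l$ with $2^l\le d(e)<2^{l+1}$, and assign the pair to the level-$l$ node $D$ containing edge $r_t+1$. This node is occupied, and $\kappa(d(e))\le\min_D\omega_n$.

Fix $D$ and $e$, and take the earliest poor pair $(t,e)$ assigned to $D$. The requests of all later such pairs are at distance less than $2^l$ from $r_t$, so they are counted in $q(e)$. Hence the values $z(e)$ of all these pairs sum to at most $\min_D\omega_n/\sqrt\Lambda$.

There are at most $5|D|$ possible edges $e$ for each $D$. By Lemma 2, the poor pairs contribute at most
$$\frac5{\sqrt\Lambda}\sum_{D\text{ occupied}}|D|\min_D\omega_n=\frac5{\sqrt\Lambda}\int_0^\infty\sum_{\substack{D\text{ occupied}\\D\subseteq\{\omega_n>\lambda\}}}|D|\,d\lambda=O(\sqrt\Lambda\,V).$$
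Now sum (3) over $t$ and apply (4). ∎

#### 2.2.3 Bounding the Number of Jumps

A *jump* of edge $e$ is a time interval $(t,t']$ such that $Y_t(e)$ and $Y_{t'}(e)$ have distance at least $\varepsilon$ in $\mathbb R/\mathbb Z$. Let $N(e)$ be the maximum number of pairwise disjoint jumps of $e$.

**Lemma 6.** *$\sum_eN(e)/\omega_n(e)=O(V)$.*

*Proof.* If $y_t(r_t)>0$, then $\Delta f_t=0$, and we ignore time $t$. For every other time, let $B_t$ be the maximal interval of mass zero that has $r_t$ as an interior vertex. Then $\Delta f_t$ is supported in $B_t$, and $Y_t$ is constant on $B_t$. Call this constant, taken modulo 1, the *label* of $t$.

If $t<t'$ and $B_t$ meets $B_{t'}$, then $B_t\subseteq B_{t'}$. Also $B_n$ is the whole path. Define the parent of $t<n$ as the first $t'>t$ with $B_{t'}\supseteq B_t$. This gives a tree rooted at $n$. For each edge $e$, the times with $e\in B_t$ form a path to the root.

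We partition the tree into classes, from the root downwards. The root is the *anchor* of the first class. A time joins its parent's class if its label is at distance less than $\varepsilon/2$ from the label of that class's anchor. Otherwise it becomes the anchor of a new class. By Lemma 4, the energies of the classes sum to at most $V$.

The classes cut the path of $e$ into consecutive segments, ending at anchors $t_1<\dots<t_{j(e)}=n$. Put $t_0=0$. Labels in one class are less than $\varepsilon$ apart, so every jump contains the first time of a segment. Thus $N(e)\le j(e)$. Furthermore,
$$|f_{t_i}(e)-f_{t_{i-1}}(e)|\ge\varepsilon/2\qquad\text{for }i\ge2. \tag{6}$$

Fix $e$ and $i$, and omit $e$ from the notation. Put
$$\sigma_t=s_t-s_{t_{i-1}},\qquad \sigma=\sigma_{t_i},\qquad \omega=\omega_{t_i},\qquad \gamma=\omega_{t_i}-\omega_{t_{i-1}},\qquad F=f_{t_i}-f_{t_{i-1}}.$$
Edge $e$ contributes
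$$E_i=\sum_{t_{i-1}<t\le t_i}\tfrac12(\sigma_{t-1}+\sigma_t)\,\Delta f_t$$
to the energy of the class of $t_i$. It contributes nothing to classes that miss its path.

Substitute $\Delta f_t=\omega_{t-1}\Delta\sigma_t+o_t$ and sum by parts. Using $|\sigma_t|\le2$ and $|o_t|\le\Delta\omega_t$, we get
$$E_i\ge\tfrac12\omega\sigma^2-4\gamma,\qquad|F-\omega\sigma|\le3\gamma.$$
Since $\gamma\le\omega$, it follows that
$$F^2/\omega\le2\omega\sigma^2+18\gamma\le4E_i+34\gamma.$$
Summing over all $i$ and $e$, and using (6), gives
$$\frac{\varepsilon^2}4\sum_e\frac{j(e)-1}{\omega_n(e)}\le38V.$$

It remains to account for one jump of each edge with $N(e)\ge1$. Such an edge has $|f_t(e)|\ge\varepsilon/2$ at some time, so $\omega_n(e)\ge\varepsilon/4$ by Lemma 3. Hence $1/\omega_n(e)=O(\omega_n(e))$ for these edges. ∎

#### 2.2.4 The Budgets of the Cells

Let $w(Q)$ be the largest budget that $Q$ has at a time when it is visible, or 0 if it is never visible.

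**Lemma 7.** *$\sum_Qw(Q)=O(\sqrt\Lambda\,V)$.*

*Proof.* We use the following observation twice.

> $(*)$ Fix $K$ and a set $U$ of edges. Over all cells $(I,b,K)$ with $I\not\subseteq U$, the level-$b$ nodes contained in $I\cap U$ have total length at most $|U|$.

Indeed, if $e$ lies in such a node, then the largest node containing $e$ and contained in $U$ has level in $[b,b+K)$. This determines the cell.

*Base cells.* Let $U$ be the set of edges that ever become active. Each has $|f_t|\ge1/4$ at some time, so $|U|\le8V$ by Lemma 3. We have $w(Q)\le2A_n(Q)$. Apply Lemma 2 to the cells with $I\subseteq U$, and $(*)$ to the others. The base cells contribute $O((1+\Lambda/K_0)V)=O(\sqrt\Lambda\,V)$.

*Other cells.* Let $P=(I,b,K)$ be a cell that is split at some time, and let $t$ be the last such time. Its children are never visible after $t$, and their counters $A_t$ sum to at most $2A_t(P)$. Since $P$ is split, $A_t(P)<KA^u_t(P)$ for both $u$. Thus
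$$\sum_{Q\text{ child of }P}w(Q)\le4\min\big(|I|,\ KA^1_n(P),\ KA^2_n(P)\big). \tag{7}$$
Also $I$ is occupied.

Let $\tau$ be the time at which $I$ becomes drained. The values of $Y_\tau\bmod1$ on $I$ lie in an arc of length $\varepsilon$. The two ramps are $5\varepsilon$ apart, so this arc has distance at least $2\varepsilon$ from one of them, say ramp $u$. Call the nodes counted in $A^u_n(P)$ the *witnesses* of $P$.

If a witness qualified at time $t'$, then $(t',\tau]$ is a jump of each of its edges. These edges have level in $[b,b+K)$ at all times in $[t',\tau)$. So for fixed $K$, the jumps that an edge receives from different cells are disjoint.

Fix $K$ and put $\lambda=K_0/K$. Let $U$ be the union of all nodes in which at least half of the edges have $\omega_n\ge\lambda$. Then $|U|\le2|\{\omega_n\ge\lambda\}|$. We bound the sum of the minima in (7) in three parts.

- For cells with $I\subseteq U$, use the term $|I|$. By Lemma 2, their total is $O((1+\Lambda/K)|U|)=O(K_0\lambda|U|)$.
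- For the remaining cells, use the term $KA^u_n(P)$. By $(*)$, witnesses contained in $U$ contribute at most $K|U|\le K_0\lambda|U|$.
- In every other witness, more than half of the edges have $\omega_n<\lambda$. These witnesses contribute at most $2K\sum_{e:\,\omega_n(e)<\lambda}N(e)$.

Now sum over $K$. Since $\lambda$ runs through powers of two, $\sum_\lambda\lambda|\{\omega_n\ge\lambda\}|\le2V$. So the first two parts total $O(K_0V)$.

In the third part, edge $e$ occurs only for $K<K_0/\omega_n(e)$. This part therefore totals at most $4K_0\sum_eN(e)/\omega_n(e)$, which is $O(K_0V)$ by Lemma 6. ∎

#### 2.2.5 The Cost of Rounding

Let $\delta_t(e)=\mathbf 1[r_t<e]$, and let $\mathrm{cost}_t$ be the distance paid for $r_t$. Define the *surcharge*
$$a_t=\mathrm{cost}_t+\|X_t-G_t\|_1-\|X_{t-1}-\delta_t-G_t\|_1.$$
Let $c_t$ be the number of edges with $u_t(e)\ne u_{t-1}(e)$ and $Y_t(e)\bmod1\in[12\varepsilon,19\varepsilon]$. Set $c_n=0$.

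Since $Y_{t-1}-\delta_t=Y_t+\Delta f_t$, we have $\|G_{t-1}-\delta_t-G_t\|_1\le m_t/\varepsilon+c_t$. The triangle inequality and telescoping give
$$\sum_t\mathrm{cost}_t\le M/\varepsilon+\sum_tc_t+\sum_ta_t. \tag{8}$$

**Lemma 8.** *$\sum_tc_t=O(\sum_Qw(Q))$.*

*Proof.* Suppose $e$ is counted in $c_t$. Every drained node containing $e$ then consists of active edges. So $e$ contributes to $A_t(P)$ for every cell $P$ containing $(e,\operatorname{lev}_t(e))$. Let $Q'$ and $Q$ govern $e$ at times $t-1$ and $t$, respectively.

Suppose first that $Q$ does not contain $(e,\operatorname{lev}_{t-1}(e))$. Levels never decrease, so this happens at most once for each pair $(e,Q)$. It thus happens at most $w(Q)$ times for each $Q$.

Otherwise $Q$ and $Q'$ are equal, or one is an ancestor of the other. Let $P$ be the higher of the two. Then $P$ changes its mode at time $t$, is visible at that time, and contains $(e,\operatorname{lev}_t(e))$. We charge $e$ to this change of mode, which receives at most $\beta_t(P)$ charges.

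While the budget is fixed, the mode can only advance in the order 1, 2, split. So there are at most three changes for each value of the budget. Positive budgets are powers of two, so $P$ receives at most $6w(P)$ charges. ∎

To bound the surcharges, we show that a request in a nearly empty interval either is paid for by its fractional cost or enlarges the nearly empty region.

**Lemma 9.** *Fix an edge $p$, a number $R$, and a set $\mathcal T$ of times. Suppose that each $t\in\mathcal T$ has an integer $g_t\ge1$ and an interval $J_t$ such that:*

- *$J_t$ contains $p$ and the first $g_t$ edges on each side of $r_t$;*
- *$|J_t|\le R$, and $J_t$ has mass at most $1/4$ at time $t$.*

*Then $\sum_{t\in\mathcal T}g_t\le4R+4\sum_{t\in\mathcal T}m_t$.*

*Proof.* It suffices to bound the contribution of the times with $m_t<g_t/4$ by $4R$. Call an edge $e$ *captured* at time $t$ if $|Y_t(e)-Y_t(p)|\le1/4$. Captured edges stay captured, and all of $J_t$ is captured at time $t$.

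If $m_t<g_t/4$, then more than half of $x_t$ lies at distance less than $g_t/2$ from $r_t$. On each side of $r_t$, consider the edges in positions $i$ with $g_t/2\le i\le g_t$. The values of $Y_{t-1}$ on any such left edge and any such right edge differ by more than $1/2$. So on one of the two sides, none of these edges was captured at time $t-1$.

Thus at least $g_t/2$ edges are newly captured at time $t$. They all lie within distance less than $R$ of $p$, and there are at most $2R$ such edges. ∎

**Lemma 10.** *$\sum_ta_t=O(M+\sum_Qw(Q))$.*

*Proof.* If a free server is located at $r_t$, then $a_t=0$. Otherwise let $j$ be the number of free servers left of $r_t$. The nearest free servers on the left and on the right would give the surcharges
$$2\sum_e[G_t(e)-j+1]_0^1\qquad\text{and}\qquad2\sum_e[j-G_t(e)]_0^1, \tag{9}$$
respectively. Each sum runs over the edges between $r_t$ and that server, and $a_t$ is at most each available value.

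If there is no free server on the left, then $j=0$ and the second value is zero. If there is none on the right, then $G_t\le n-t=j-1$ and the first value is zero.

We need only consider times with $a_t>0$. Then both values in (9) are available and positive, and $t<n$. Let
$$J=\{e:\ 12\varepsilon<Y_t(e)-(j-1)<19\varepsilon\}.$$
A positive left term requires the lower inequality, and a positive right term requires the upper one. As $Y_t$ is monotone, $J$ is an interval containing both edges at $r_t$ and all edges with a positive term in (9).

Let $h$ be the smaller of the numbers of edges of $J$ on the two sides of $r_t$. Then $a_t\le2h$. The mass of $J$ is less than $7\varepsilon$, so at most eight undrained nodes of any one level meet $J$.

Choose an edge of $J$ of maximum level $l$. Let $Q=(I,b,K)$ govern it, with mode $u$. The drained level-$l$ node containing this edge consists of active edges, so $2^l\le w(Q)$. No drained node of level $l+1$ meets $J$, so $|J|\le16w(Q)$. We assign time $t$ to $Q$ and distinguish two cases.

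*Case 1: $J\not\subseteq I$.* Then $J$ contains the first or the last edge of $I$. For each of these two choices of $p$, apply Lemma 9 with $g_t=h$, $J_t=J$ and $R=16w(Q)$.

*Case 2: $J\subseteq I$.* An edge of $J$ that is not governed by $Q$ has level below $b$. There are at most $8\cdot2^b$ such edges. Let
$$J'=\{e:\ \alpha_u<Y_t(e)-(j-1)<\alpha_u+\varepsilon\}\subseteq J,$$
and let $h'\ge0$ be the smaller of the numbers of edges of $J'$ on the two sides of $r_t$.

If we replace $G_t$ by $\rho_u(Y_t)$ in (9), then either one sum vanishes or all positive terms belong to $J'$. Consequently
$$a_t\le2h'+16\cdot2^b.$$

*Case 2a: $h'<2^b$.* Put $g_t=\min(h,2^b)$, so that $a_t\le18g_t$. Among the drained level-$b$ nodes meeting $J$, let $D$ be one nearest to $r_t$. Let $J_t$ be the smallest interval containing $D$ and the first $g_t$ edges on each side of $r_t$. It has length at most $11\cdot2^b$ and mass at most $8\varepsilon=1/4$.

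The node $D$ is counted in $A_t(Q)$, so at most $w(Q)/2^b$ different nodes $D$ occur for $Q$. For each of them, apply Lemma 9 with $p$ its first edge and $R=11\cdot2^b$.

*Case 2b: $h'\ge2^b$.* Let $g_t=2^i$ be the largest power of two not exceeding $h'$. Then $b\le i<b+K$ and $a_t\le20g_t$. Let $J_t\subseteq J'$ consist of the first $g_t$ edges on each side of $r_t$. It contains a node $D$ of level $i$.

All level-$b$ nodes in $D$ are counted in $A^u_t(Q)$. Since $Q$ is visible and has mode $u$, this counter is at most $w(Q)/K$. So for fixed $Q$, $u$ and $i$, at most $w(Q)/(K2^i)$ different nodes $D$ occur. For each of them, apply Lemma 9 with $p$ its first edge and $R=2^{i+1}$. There are two values of $u$ and at most $K$ values of $i$.

In each case, the values of $R$ in the applications belonging to $Q$ sum to $O(w(Q))$. Each time with $a_t>0$ is used in one application and has $a_t=O(g_t)$. The lemma follows. ∎

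### 2.3 Summary

**Theorem 11.** *Algorithm 1 is $O(\sqrt{\Lambda(S)})$-competitive on every $S$.*

*Proof.* If $\mathrm{OPT}=0$, every request finds a free server at its own site, and the algorithm pays nothing. Otherwise $\mathrm{OPT}\ge1$, and $V=O(\mathrm{OPT})$ by Lemma 3. By (8) and Lemmas 8 and 10, the cost is $O(M+\sum_Qw(Q))$. By Lemmas 5 and 7, this is $O(\sqrt\Lambda\,V)$. The three initial simplifications lose only a constant factor. ∎

## 3 A Lower Bound for Every Placement

Fix $S$, and write $\Lambda=\Lambda(S)$. Every competitive ratio is at least 1, so we may assume $\Lambda\ge18$. Translate and scale so that an interval attaining the maximum in the definition of $\Lambda$ is $[0,1]$. We first find many disjoint pairs of sites in this interval, at many scales, and then build a random request sequence from them.

**Lemma 12.** *There are families $\mathcal P_0,\mathcal P_1,\dots$ of pairs of sites in $[0,1]$ with the following properties.*

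1. *All nonempty families have indices of the same parity, and no site is used twice.*
2. *The sites used by $\mathcal P_j$ are at distance at least $2^{-j}$ from each other. Its pairs span disjoint intervals, each of length at most $2^{1-j}$.*
3. *$W:=\sum_j2^{-j}|\mathcal P_j|\ge3(\Lambda-9)/40$.*

*Proof.* Consider only sites and gaps in $[0,1]$. For each $j\ge0$, start at 0 and repeatedly select the first site at distance at least $2^{-j}$ to the right of the last selected one. Let $n_j$ be the number of selected sites.

Every gap of length at most $2^{-j}$ lies in $[p,p+2^{1-j}]$ for some selected $p$. Summing over $j$ gives
$$\sum_j2^{1-j}n_j\ge\sum_{\text{gaps }\ell}\ell\log_2(1/\ell)=\Lambda-1.$$

Call a pair of consecutive selected sites *short* if their distance is at most $2^{1-j}$. Any other such pair encloses a gap longer than $2^{-j}$, and
$$\sum_j2^{-j}\,|\{\text{gaps longer than }2^{-j}\}|\le\sum_{\text{gaps }\ell}2\ell=2.$$
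Give each pair of index $j$ the value $2^{-j}$. There are $n_j-1$ consecutive pairs of index $j$, so the short pairs have total value at least $(\Lambda-1)/2-2-2=(\Lambda-9)/2$.

For each $j$, keep the first, third, fifth, … short pair. Then keep the parity class of indices with the larger total value. At least $(\Lambda-9)/8$ remains.

Finally, go through the indices in increasing order and discard every pair that shares a site with a pair already kept. Let $\mathcal P_j$ be the pairs kept at index $j$. A kept pair of index $i$ eliminates at most two pairs at each of the indices $i+2,i+4,\dots$. Their total value is at most $\frac23\,2^{-i}$. Hence $W+\frac23W\ge(\Lambda-9)/8$. ∎

**Constructing the Request Sequence:** First issue at every site as many requests as it has servers, but one fewer if the site belongs to a pair. Then play one round for each nonempty family, in decreasing order of $j$. In round $j$, independently choose one site of each pair in $\mathcal P_j$ uniformly at random, and issue two requests there. There are $n$ requests in total.

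**Theorem 13.** *Every randomized algorithm has competitive ratio $\Omega(\sqrt{\Lambda(S)})$ on $S$.*

*Proof.* For a point $x$ that is not a site, consider the number of servers minus the number of requests to its left. This is a sum of independent uniform signs, one for each pair whose interval contains $x$. If there are $D(x)$ such pairs, then Jensen's inequality gives
$$\mathbb E[\mathrm{OPT}]\le\int_0^1\sqrt{D(x)}\,dx\le\Big(\int_0^1D(x)\,dx\Big)^{1/2}\le\sqrt{2W}.$$

Now fix an algorithm and condition on its state at the start of round $j$. Exactly $2\sum_{i\le j}|\mathcal P_i|$ servers are free. For each site $p$ used by $\mathcal P_j$, let $c(p)$ be the number of free servers at distance less than $2^{-j-1}$ from $p$. These neighborhoods are disjoint.

With probability $1/2$ the site $p$ is chosen, and then at least $2-c(p)$ of its requests cost at least $2^{-j-1}$ each. So the expected cost of the round is at least
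$$2^{-j-1}\sum_p\frac{2-c(p)}2\ \ge\ 2^{-j-1}\Big(|\mathcal P_j|-\sum_{i<j}|\mathcal P_i|\Big).$$
All rounds have indices of the same parity. The expected total cost is therefore at least $\frac12(W-W/3)=W/3$.

An algorithm that is $c$-competitive on $S$ must thus satisfy $W/3\le c\sqrt{2W}$. By Lemma 12, $c\ge\sqrt{W/18}=\Omega(\sqrt\Lambda)$. ∎

Theorems 11 and 13 together prove Theorem 1.
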